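\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}
\newenvironment{pf}{\noindent{\bf Proof.}}{\hfill $\square$\medskip}

\def\PP{{\mathbb P}}
\def\fm{{\mathfrak m}}
\def\cI{{\mathcal I}}
\def\cX{{\mathcal X}}
\def\Gr{{\sf Gr}\,}
\def\QGr{{\sf QGr}\,}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\uExt}{\underline{Ext}}
\DeclareMathOperator{\uHom}{\underline{Hom}}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\pdim}{pdim}
\DeclareMathOperator{\GKdim}{GKdim}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title{Non-commutative quadrics without chain conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
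Let $S$ be a Koszul Artin-Schelter regular algebra, $z$ a normal regular element of degree two, and $A=S/(z)$. Smith and Van den Bergh attached to $A$ an analogue $C(A)$ of the even Clifford algebra and showed, for a class of noetherian quadric surfaces, that $\Proj A$ is smooth exactly when $C(A)$ is semisimple. We prove this criterion in every dimension with no chain condition. For surfaces we show that the chain condition is automatic: if $S$ has Hilbert series $(1-t)^{-4}$, then $A$ is noetherian and $S$ is a noetherian domain. Moreover, $A$ is a domain if and only if $z$ is irreducible. We also prove that every noetherian Artin-Schelter regular algebra of dimension four generated in degree one is Auslander regular and Cohen-Macaulay, whether or not it contains a quadric. The main new tool is a growth inequality for graded modules that are infinite in both directions.
\end{abstract}

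\maketitle

\section{Introduction}

\subsection{}
Let $S$ be a Koszul Artin-Schelter regular algebra, let $z\in S_2$ be normal and regular, and put $A=S/(z)$. We call $Q=\Proj A$ a quadric hypersurface, and a quadric surface when $H_S(t)=(1-t)^{-4}$. Smith and Van den Bergh \cite{SV} associated to $A$ a finite dimensional algebra $C(A)$. Their main result, \cite[Thm. 5.6]{SV}, says that a quadric surface is smooth if and only if $C(A)$ is semisimple, provided that $S$ is noetherian, $z$ is central, and $A$ is a domain.

He and Ye \cite[Thm. 0.2]{HY} extended this to all dimensions and to rings $A$ with zero divisors. Mori and Ueyama \cite[Thm. 5.5]{MU} allowed $z$ to be normal. Both papers require $S$ to be noetherian.

\subsection{}
We remove the noetherian hypothesis in two senses. First, it is not needed. Theorem \ref{thm.smooth} shows that, in every dimension and with no chain or growth condition, $Q$ is smooth if and only if $C(A)$ is semisimple.

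Second, for surfaces it is always satisfied. Theorem \ref{thm.noeth} shows that if $H_S(t)=(1-t)^{-4}$, then $A$ is noetherian and $S$ is a noetherian domain. Artin and Schelter \cite{AS} asked whether regular algebras of polynomial growth are noetherian. In dimension three this was settled by means of point schemes \cite{ATV1}, and that result covers the four-dimensional algebras having a normal regular element of degree one. The general four-dimensional case is open, and even the domain property is a hypothesis in the recent classification \cite{I}. Our theorem settles the case of Hilbert series $(1-t)^{-4}$ with a normal regular element of degree two. It uses no classification and no point scheme.

\subsection{}
The theory of lines on $Q$ needs $S$ to be Auslander regular and Cohen-Macaulay. In \cite[Sect. 6]{SV} these properties are obtained using the fact that $A$ is a domain. Mori, Ueyama and Wu \cite[Sect. 3.1]{MUW} impose them as an extra condition $(*)$, noting that no quantum $\PP^3$ is known to violate it. Theorem \ref{thm.ausl} shows that none does. Both properties hold for every noetherian regular algebra of dimension four generated in degree one.

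The authors of \cite{MUW} also replace the hypothesis that $A$ is a domain by the more easily checked one that $z$ is irreducible, and suggest that the two may sometimes be equivalent. Theorem \ref{thm.domain} shows that for quadric surfaces they always are.

\subsection{}
The results in dimension four rest on Lemma \ref{lem.growth}. If a module $M$ over a graded algebra $R$ is infinite in both directions and is simple in a suitable sense, then $\dim M_{-n}\cdot\dim M_n$ is at most a constant times $\dim R_{2n}$. We show that a failure of the noetherian or Cohen-Macaulay property would produce a module violating this inequality.

Several ingredients are borrowed. Lemma \ref{lem.growth} is in the spirit of Jacobson's density theorem and of Joseph's proof of Bernstein's inequality. Section \ref{sect.mcm} adapts to infinitely generated modules the known dictionary between matrix factorizations \cite{E} and Clifford modules; see \cite{BEH}, \cite{SV}, \cite{MU} and \cite{G}. Comparing ranks in a truncated resolution, as in Lemma \ref{lem.approx}, was suggested by work of De Naeghel and Van den Bergh \cite{DV}. The parity arguments and the use of the double-Ext spectral sequence go back to \cite{ATV2}.

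\subsection{}
We do not prove that higher dimensional quadrics of polynomial growth are noetherian. As section \ref{sect.open} explains, the next case already contains the question of Artin and Schelter for all Koszul regular algebras with Hilbert series $(1-t)^{-4}$.

\section{Preliminaries}

{\it Throughout, $k$ is an algebraically closed field. Graded algebras are connected and generated by finitely many elements of degree one. They are not assumed noetherian unless we say so.}

\subsection{Graded modules}
Modules over a graded algebra $R$ are graded, and are right modules unless stated otherwise. We write $\Gr R$ for their category, $\uHom$ and $\uExt$ for the graded Hom and Ext groups, $\Omega$ for the syzygy in a minimal free resolution, and $\fm=R_{\ge1}$.

Put $h_M(n)=\dim_k M_n$ and $\Delta h(n)=h(n)-h(n-1)$. A module $M$ is {\sf locally finite} if every $h_M(n)$ is finite, and {\sf left bounded} if $M_n=0$ for $n\ll0$. The {\sf torsion} submodule $\tau M$ consists of the elements killed by a power of $\fm$. The quotient $M/\tau M$ is torsion-free, and finitely generated torsion modules are finite dimensional. The {\sf saturation} of a submodule $X\subset M$ is the preimage of $\tau(M/X)$, and $X$ is {\sf saturated} if it equals its saturation.

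\subsection{Non-commutative spaces}
Let $R$ be Koszul or noetherian. Following \cite{AZ}, $\Proj R$ is the space whose category of quasi-coherent sheaves is the quotient $\QGr R$ of $\Gr R$ by the torsion modules. It is {\sf smooth} if $\QGr R$ has finite global dimension.

Let $\pi$ be the quotient functor, $\omega$ its right adjoint, and $H^i_\fm=\varinjlim\uExt^i_R(R/R_{\ge n},-)$. Since $k$ has a resolution by finitely generated free modules, \cite[Sect. 4.1]{BV} gives $\omega\pi M=\varinjlim\uHom_R(R_{\ge n},M)$ and a triangle
\begin{equation}\label{eq.triangle}
{\bf R}\tau M\to M\to{\bf R}\omega(\pi M)\to,\qquad {\bf R}^i\tau=H^i_\fm.
\end{equation}
In particular, $\omega\pi M$ is torsion-free, and there is an exact sequence
$$0\to\tau M\to M\to\omega\pi M\to H^1_\fm(M)\to0.$$

\subsection{Regular algebras}
An algebra $S$ is {\sf regular} of dimension $d$ if it has global dimension $d$ and, on both sides, $\uExt^i_S(k,S)$ is zero for $i\ne d$ and is $k(\ell)$ for $i=d$. No growth condition is included. Our regular algebras will be noetherian or Koszul, and in the Koszul case $\ell=d$.

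Dualizing the resolution of $k$ gives $\Tor^S_d(M,k)\cong\uHom_S(k,M)(-\ell)$. So a left bounded module is torsion-free if and only if its projective dimension is less than $d$. Therefore, for left bounded $M$,
\begin{equation}\label{eq.sat}
\pdim M\le d-2 \hbox{ and } X\subset M \hbox{ saturated}\quad\Longrightarrow\quad\pdim X\le d-2.
\end{equation}

Write $E^iM=\uExt^i_S(M,S)$ and $h^i_M(n)=\dim_k H^i_\fm(M)_n$. Local duality needs no chain condition \cite[Thm. 5.1]{V}. It gives natural isomorphisms of graded vector spaces
\begin{equation}\label{eq.dual}
H^i_\fm(M)^*\cong(E^{d-i}M)(-\ell).
\end{equation}

A module is {\sf perfect} if it has a finite resolution by finitely generated free $S$-modules. Finite dimensional modules are perfect. If two terms of a short exact sequence are perfect, so is the third. By (\ref{eq.dual}), the local cohomology of a perfect module is locally finite and vanishes in large degree.

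\subsection{Hilbert polynomials}\label{sect.hilb}
Suppose $d=4$ and $H_S(t)^{-1}$ is one of
$$(1-t)^4,\qquad(1-t)^3(1-t^2),\qquad(1-t)^2(1-t^2)(1-t^3).$$
If $M$ is perfect, then $h_M$ agrees in large degree with a function $P_M$ that is the sum of a polynomial and a periodic function. In the first case $P_M$ is a polynomial. For all $n$,
\begin{equation}\label{eq.euler}
P_M(n)=h_M(n)-h^0_M(n)+h^1_M(n)-h^2_M(n)+h^3_M(n)-h^4_M(n).
\end{equation}
Indeed, both sides are additive, and they agree for $M=S$ by (\ref{eq.dual}) and the equality $H_S(t^{-1})=t^\ell H_S(t)$. The first two terms on the right vanish for $n\ll0$.

\section{Maximal Cohen-Macaulay modules}\label{sect.mcm}

In this section and the next, $S$ is a Koszul regular algebra of dimension $d$, $z\in S_2$ is normal and regular, $A=S/(z)$, and $Q=\Proj A$.

Let $M$ be an $A$-module. Then $E^0M=0$, and Rees' lemma identifies $E^{i+1}M$ with $\uExt^i_A(M,A)$ up to a shift and a twist by an automorphism. The modules $H^i_\fm(M)$ and $\omega\pi M$ are the same over $A$ as over $S$, because $\Tor_1^S(S/S_{\ge n},A)$ lives in degrees $n$ and $n+1$ and so contributes nothing in the limit. The symbol $\pdim$ and the word perfect will always refer to $S$, whereas syzygies are taken over $A$.

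\subsection{The algebra $C(A)$}
By \cite[Thm. 1.2, Cor. 1.4]{ST}, $A$ is Koszul and there is a normal regular element $w\in A^!_2$ with $A^!/(w)=S^!$. If $\{x_\alpha\}$ and $\{\xi_\alpha\}$ are dual bases of $S_1$ and $A^!_1$, we can scale $w$ so that
\begin{equation}\label{eq.wz}
\sum_{\alpha,\beta}\xi_\alpha\xi_\beta\otimes x_\alpha x_\beta=w\otimes z\quad\hbox{in }A^!_2\otimes S_2.
\end{equation}
Put $B=A^![w^{-1}]$ and $C=C(A):=B_0$. The ring $B$ is strongly graded. Since $S^!_i=0$ for $i>d$, we have $B_i=A^!_i$ for $i\ge d-1$, and $\dim_k C=\sum_i\dim_k S^!_{2i}$.

\subsection{Linear factorizations}
For a finite dimensional left $C$-module $U$, set $U_i=B_{-i}\otimes_CU$ and
$$\partial_i=\sum_\alpha\xi_\alpha\otimes x_\alpha:\;U_{i+1}\otimes S(-i-1)\to U_i\otimes S(-i),\qquad G(U):=\coker\partial_0.$$

\begin{lemma}\label{lem.G}
With this notation:
\begin{enumerate}
\item every $\partial_i$ is injective, and $G$ is an exact functor to $A$-modules;
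\item $G(U)\cong\Omega^j\bigl(G(U_{-j})(j)\bigr)$ for all $j\ge0$, and $G(U)$ has a linear resolution over $A$;
\item a map $G(U)\to G(U')$ in $\Gr A$ restricts in degree zero to a $C$-linear map $U\to U'$;
\item if $C$ is semisimple, $G(U)$ is a summand of a finite direct sum of copies of $(\Omega^dk)(d)$.
\end{enumerate}
\end{lemma}
\begin{pf}
(1) By (\ref{eq.wz}), $\partial_i\partial_{i+1}=w\otimes z$. This map is injective with image $U_i\otimes Sz$. Exactness of $G$ follows from the snake lemma.

(2) If $\partial_i(x)\in U_i\otimes Sz$, then $\partial_i(x)=\partial_i\partial_{i+1}(y)$ for some $y$, so $x=\partial_{i+1}(y)$. Thus the $\partial_i$ reduce modulo $z$ to an exact linear complex.

(3) The map lifts to the linear resolutions, giving maps $U_i\to U_i'$, $i\ge0$, that commute with the $\xi_\alpha$. Now use $C=A^!_{2d}w^{-d}$.

(4) The $i^{\rm th}$ term of the Koszul complex of $A$ is $(A_i^!)^*\otimes A(-i)$, so $(\Omega^dk)(d)\cong G(B_d^*)$. Since $B_d$ is an invertible $C$-bimodule, $B_d^*$ is faithful. It therefore contains every simple $C$-module.
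\end{pf}

\begin{lemma}\label{lem.filt}
Let $Z$ be a left bounded, locally finite $A$-module with $\pdim Z\le1$, and put $Z^n=Z_{\le n}A$. Then $\pdim Z/Z^n\le1$ and
$$Z^n/Z^{n-1}\cong A(-n)^r\oplus G(U)(-n)$$
for some $r\ge0$ and some finite dimensional $C$-module $U$, both depending on $n$.
\end{lemma}
\begin{pf}
Let $\phi:F_1\to F_0$ be the minimal $S$-resolution of $Z$, viewed as a column-finite matrix. Since $Zz=0$, there is a matrix $\psi$ with $\phi\psi=z$. Define the automorphism $\nu$ by $sz=z\nu(s)$. Then $\phi\psi\nu(\phi)=\phi z$, so $\psi\nu(\phi)=z$.

By Nakayama's lemma we can choose bases so that $\psi$ is the direct sum of an identity matrix and a matrix with entries in $\fm$. The two equations then force $\phi$ to split off a corresponding block $z$, which gives a free summand of $Z$. So we may assume that $\phi$ and $\psi$ both have entries in $\fm$.

Let the $n^{\rm th}$ block consist of the basis elements of $F_0$ of degree $n$ and those of $F_1$ of degree $n+1$. For degree reasons $\phi$ and $\psi$ are block triangular, and the diagonal blocks $\phi_n,\psi_n$ are finite matrices of linear forms. The two equations hold for the diagonal blocks, and also for the corners formed by the blocks of index $\le n$ or of index $>n$. The corresponding pieces of $\phi$ are therefore injective. By the snake lemma they resolve $Z^n/Z^{n-1}$, $Z^n$ and $Z/Z^n$ respectively.

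In the doubly infinite sequence $\ldots,\phi_n,\psi_n,\nu(\phi_n),\nu(\psi_n),\ldots$ the product of any two consecutive terms is $z$. Write each term as $\sum\xi_\alpha\otimes x_\alpha$, where the $\xi_\alpha$ are now linear operators. These operators satisfy the relations of $A^!$ because the products vanish in $A$, and $w$ acts bijectively by (\ref{eq.wz}). We obtain a graded $B$-module, so $\coker\phi_n\cong G(U)(-n)$ for some $U$.
\end{pf}

\section{Smoothness}

\begin{theorem}\label{thm.smooth}
Let $S$ be any Koszul regular algebra, $z\in S_2$ a normal regular element, and $A=S/(z)$. Then $Q=\Proj A$ is smooth if and only if $C(A)$ is semisimple.
\end{theorem}
\begin{pf}
($\Leftarrow$)
Let $N$ be an $A$-module and $\cI^\bullet$ an injective resolution of $\pi N$. Then $\omega\cI^\bullet$ is a complex of torsion-free injective modules. By (\ref{eq.triangle}) its cohomology in degree $q\ge1$ is $H^{q+1}_\fm(N)$, which vanishes for $q\ge d$. So $\omega\cI^{\ge d}$ is an injective resolution of a module $Y$, and $\uExt^i_A(k,Y)=0$ for all $i$. By Lemma \ref{lem.G}(4), $\uExt^1_A(G(U),Y)=0$ for all $U$.

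Let $M$ be cyclic and $Z=\Omega^{d-1}M$. Then $\pdim Z\le1$, so $\uExt^1_A(Z^n/Z^{n-1},Y)=0$ for all $n$ by Lemma \ref{lem.filt}. An extension of $Z$ by a shift of $Y$ can thus be split compatibly over the successive $Z^n$. Hence $\uExt^d_A(M,Y)=0$. By Baer's criterion $Y$ has injective dimension less than $d$. For every module $M$ and every $i>2d$ we get
$$\Ext^i_Q(\pi M,\pi N)\cong\Ext^{i-d}_{\Gr A}(M,Y)=0.$$

($\Rightarrow$)
Suppose $C$ is not semisimple, and choose a non-split extension of finite dimensional modules $0\to U'\to U''\to U\to0$. Put $N=G(U')$. By Lemma \ref{lem.G}(1) and (3), $\Ext^1_{\Gr A}(G(U),N)\ne0$. For $j\ge d$ put $M=G(U_{-j})(j)$. By Lemma \ref{lem.G}(2), $\Ext^{j+1}_{\Gr A}(M,N)\ne0$.

By (\ref{eq.dual}), the only non-zero local cohomology module of $N$ is $H=H^{d-1}_\fm(N)$, and it lives in degrees $\le1-d$. The triangle (\ref{eq.triangle}) gives an exact sequence
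$$\Ext^{j+2-d}_{\Gr A}(M,H)\to\Ext^{j+1}_{\Gr A}(M,N)\to\Ext^{j+1}_Q(\pi M,\pi N).$$
Term number $j+2-d$ in the minimal resolution of $M$ is generated in degree $2-d$, so the first group is zero. Hence the last group is non-zero for every $j\ge d$.
\end{pf}

{\bf Remark.}
There are smooth quadrics that are not noetherian. Let $T$ be the homogeneous coordinate ring of five general points in $\PP^3$, and let $w\in T_2$ vanish at none of them. The ring $T$ is Gorenstein, and is Koszul by \cite{K}. So $T/(w)$ is Koszul and Frobenius, and its quadratic dual $S$ is regular \cite[Prop. 5.10]{Sm}. By \cite{ST}, $A=T^!$ is a quadric in $S$, and $C(A)\cong k^5$. But $H_A(t)=(1+t)/(1-3t+t^2)$ grows exponentially, so $A$ is not noetherian \cite{SZ}.

\section{Modules that are not left bounded}

\subsection{A growth inequality}

\begin{lemma}\label{lem.growth}
Let $M$ be a locally finite module over a graded algebra $R$. Suppose that
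\begin{enumerate}
\item[(a)] $mR_1\ne0$ for every non-zero homogeneous $m\in M$ of negative degree;
\item[(b)] $M_{\ge0}=M_0R$;
\item[(c)] every submodule that is not left bounded contains $M_n$ for $n\gg0$.
\end{enumerate}
Then there is a constant $\kappa$ such that $h_M(-n)\,h_M(n)\le\kappa\dim_kR_{2n}$ for $n\gg0$.
\end{lemma}
\begin{pf}
\underline{Step 1.} There is an $r\ge1$ such that $mR_{2r}=M_r$ for all $0\ne m\in M_{-r}$.

\underline{Proof:}
For $j\ge1$, let $\Sigma_j$ be the set of subspaces $V\subset M_0$ such that $VR_j\ne M_j$ and $mR_j\subset V$ for some $0\ne m\in M_{-j}$. Both conditions say that a linear map depending on $V$ has small rank. So $\Sigma_j$ is closed in the union of the Grassmannians of $M_0$. By (a) and (b), $\Sigma_{j+1}\subset\Sigma_j$.

If no $\Sigma_j$ is empty, then, since the chain stabilizes, some $V$ lies in all of them. The spaces
$$K_{-j}=\{m\in M_{-j}\mid mR_j\subset V\},\qquad K_j=VR_j\qquad(j\ge0)$$
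then form a submodule contradicting (c). So some $\Sigma_r$ is empty. Given $0\ne m\in M_{-r}$, apply this to $V=mR_r$. $\lozenge$

\underline{Step 2.}
Put $\kappa=h_M(-r)$ and let $n\ge r$. If $\kappa=0$, then $M_{-n}=0$ by (a) and we are done. Otherwise let $s=\lceil h_M(-n)/\kappa\rceil$. We choose $m_1,\ldots,m_s\in M_{-n}$ and $a_1,\ldots,a_s\in R_{n-r}$ successively so that
$$m_ia_i\ne0\qquad\hbox{and}\qquad m_ia_j=0\ \hbox{ for }j<i.$$
A non-zero $m_i$ exists because it is subject to at most $(i-1)\kappa<h_M(-n)$ linear conditions, and then $a_i$ exists by (a).

Let $v=(m_1,\ldots,m_s)\in M^{s}$. The $j^{\rm th}$ coordinate of $va_j$ is a non-zero element of $M_{-r}$, and its later coordinates vanish. By Step 1, (b), and induction on $j$, the space $vR_{2n}$ contains the first $j$ copies of $M_n$. Hence $s\,h_M(n)\le\dim_kR_{2n}$.
\end{pf}

\subsection{Modules of bounded growth}

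\begin{lemma}\label{lem.recur}
Let $R$ be Koszul or noetherian. If $L\ne0$ is a torsion-free $R$-module with $h_L$ bounded, then $\omega\pi L$ is not left bounded.
\end{lemma}
\begin{pf}
Suppose the relations of $R$ have degree at most $s$. Then $R_{\ge n}$ is generated in degree $n$ and has relations in degrees at most $n+s$. Choose an infinite set $I$ of positive integers $m$ on which the vector $(h_L(m),\ldots,h_L(m+s))$ is constant. After choosing bases, the action of $R_1$ on $L_m\oplus\cdots\oplus L_{m+s}$ is a point $p_m$ of a fixed affine space.

Fix $n\ge1$. For $m\in I$, the space $\uHom_R(R_{\ge n},L)_{m-n}$ is the solution space of a linear system whose coefficients are fixed polynomial functions of $p_m$. So there is a closed set $W_n$ such that this space is non-zero exactly when $p_m\in W_n$. Since $L$ is torsion-free,
$$L_{m-n}\subset\uHom_R(R_{\ge n},L)_{m-n}\subset(\omega\pi L)_{m-n},$$
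and $L_{m-n}\ne0$ for $m\gg0$. Thus $p_m\in W_n$ for all large $m\in I$.

The Zariski closures of the sets $\{p_m\mid m\in I,\ m\ge j\}$ decrease with $j$, so they stabilize. Hence some $p_{m_0}$ lies in all these closures, and therefore in every $W_n$. So $(\omega\pi L)_{m_0-n}\ne0$ for all $n\ge1$.
\end{pf}

\begin{corollary}\label{cor.parity}
Let $S$ be as in section \ref{sect.hilb} and let $L$ be perfect with $E^0L=0$ and $\pdim L\le2$. If $h_L$ grows at most linearly and $h^2_L$ is bounded, then $L=0$.
\end{corollary}
\begin{pf}
By (\ref{eq.dual}), $h^0_L=h^1_L=h^4_L=0$. By (\ref{eq.euler}), $P_L(n)\ge-h^2_L(n)$ for $n\ll0$. So $P_L$ is bounded below at both ends. Being a linear function plus a periodic one, it is bounded. As $\omega\pi L=L$ is left bounded, Lemma \ref{lem.recur} gives $L=0$.
\end{pf}

\section{The Auslander property}

In this section $S$ is any noetherian regular algebra of dimension four, generated in degree one. By \cite[Thm. 3.9]{ATV2} and \cite[Prop. 1.4, Cor. 1.5]{LPWZ}, $S$ is a domain and its Hilbert series is one of those in section \ref{sect.hilb}. All statements also hold for left modules.

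Let $M$ be finitely generated, and put $j(M)=\inf\{i\mid E^iM\ne0\}$. Let $D$ be the graded quotient ring of $S$. Then $\GKdim M=4$ if and only if $M\otimes_SD\ne0$, if and only if $E^0M\ne0$. Also, $\GKdim E^iM\le3$ for $i\ge1$.

If $\GKdim M\le3$, then $E^1M\cong\uHom_S(M,D/S)$. The module $D/S$ is the directed union of the submodules $a^{-1}S/S$, each of which is a shift of $S/aS$. Thus, when $\GKdim M\le3$,
\begin{equation}\label{eq.E1}
E^1M\ne0\iff\uHom_S(M,S/aS)\ne0\hbox{ for some homogeneous }a\ne0.
\end{equation}

\begin{proposition}\label{prop.three}
If $M$ is finitely generated and $\GKdim M=3$, then $E^1M\ne0$.
\end{proposition}
\begin{pf}
First let $N$ be any finitely generated torsion-free module with $\GKdim N=3$ and $E^1N=0$. Then $h^0_N=h^3_N=h^4_N=0$, so (\ref{eq.euler}) gives
\begin{equation}\label{eq.both}
h_{\omega\pi N}(n)=P_N(n)+h^2_N(n)\ge\epsilon n^2\qquad\hbox{for }|n|\gg0
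\end{equation}
with $\epsilon>0$.

Suppose $E^1M=0$. By (\ref{eq.E1}) this passes to quotients of $M$, so we may assume that every proper quotient has GK-dimension at most two. Then every non-zero submodule has GK-dimension three. The module $\omega\pi M$ is locally finite and agrees with $M$ in large degree. By (\ref{eq.both}) it is not left bounded.

Among the saturated submodules of $\omega\pi M$ that are not left bounded, choose $K$ with $\dim_kK_0$ minimal. Put $N=K_{\le0}S$, and replace $K$ by the saturation of $N$; this does not change $K_{\le0}$. Then $N_{\ge0}=K_0S$ is non-zero, so has GK-dimension three, and $K=\omega\pi(N_{\ge0})$.

If $X\subset N$ is not left bounded, then its saturation contains $K_0$ by minimality. So $N_{\ge0}/X_{\ge0}$ is finitely generated and torsion. Thus $N$ satisfies the hypotheses of Lemma \ref{lem.growth}.

Let $T$ be a shift of some $S/aS$. It is left bounded, and $\omega\pi T=T$ because $\pdim T\le1$. A map $N_{\ge0}\to T$ therefore extends to a map $K\to T$. The kernel of this extension is saturated and not left bounded, so it contains $K_0$. Hence the original map is zero, and $E^1(N_{\ge0})=0$ by (\ref{eq.E1}).

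Now (\ref{eq.both}) applies to $N_{\ge0}$, so $h_N(-n)h_N(n)$ grows at least like $n^4$. Since $\dim_kS_{2n}$ grows like $n^3$, this contradicts Lemma \ref{lem.growth}.
\end{pf}

\begin{theorem}\label{thm.ausl}
Let $S$ be a noetherian regular algebra of dimension four generated in degree one, and let $M\ne0$ be a finitely generated graded module. Then
\begin{enumerate}
\item $j(M)+\GKdim M=4$ (the {\sf Cohen-Macaulay property});
\item $j(N)\ge i$ for every graded submodule $N\subset E^iM$ (the {\sf Auslander property}).
\end{enumerate}
\end{theorem}
\begin{pf}
In Steps 1 and 2 we may assume $M$ is torsion-free, so that $E^4M=0$. We use the spectral sequence with $E_2^{p,-q}=E^pE^qM$, which converges to $M$ placed in total degree zero. Recall that $E_2^{0,-q}=0$ for $q\ge1$.

\underline{Step 1.} $\GKdim E^3M\le1$.

\underline{Proof:}
Put $Y=E^3M$. For $p\le2$, no non-zero differential enters or leaves $E^{p,-3}$, so $E^pY=0$. By Proposition \ref{prop.three}, $\GKdim Y\le2$. By (\ref{eq.euler}), $P_Y(n)=h^1_Y(n)\ge0$ for $n\ll0$, so $P_Y$ is bounded. $\lozenge$

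By (\ref{eq.dual}), it follows that $h^1_N$ is bounded for every finitely generated $N$.

\underline{Step 2.} $\GKdim E^2M\le2$.

\underline{Proof:}
Put $Y=E^2M$. The differential $E_2^{1,-2}\to E_2^{3,-3}$ must be injective, so $\GKdim E^1Y\le1$ by Step 1. Thus $h^1_Y$ and $h^3_Y$ are bounded. By (\ref{eq.euler}), $P_Y(n)$ is bounded above for $n\ll0$, so it has no quadratic term. $\lozenge$

\underline{Step 3.} If $\GKdim M\le2$, then $E^1M=0$.

\underline{Proof:}
Let $T=S/aS$ with $a\ne0$, and let $L$ be its largest submodule of GK-dimension at most two. Then $L$ is saturated, so $\pdim L\le2$ by (\ref{eq.sat}). Also $H^2_\fm(L)\cong H^1_\fm(T/L)$, so $h^2_L$ is bounded. By Corollary \ref{cor.parity}, $L=0$. Now use (\ref{eq.E1}). $\lozenge$

We can now prove (1). It is clear when $\GKdim M$ is $0$ or $4$, and is Proposition \ref{prop.three} when $\GKdim M=3$. In the remaining cases, Step 3 gives $P_M(n)=h^1_M(n)-h^2_M(n)$ for $n\ll0$. If $\GKdim M=2$, the left side is negative, so $E^2M\ne0$.

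If $\GKdim M=1$, then $h^2_M$ is bounded, so $E^2M$ has bounded Hilbert function. Dualizing a free resolution $F_\bullet$ of $M$ gives an exact sequence
$$0\to E^0F_0\to E^0F_1\to\ker(E^0F_2\to E^0F_3)\to E^2M\to0.$$
The kernel has projective dimension at most two by (\ref{eq.sat}), and hence so does $E^2M$. Therefore $\omega\pi E^2M=E^2M$, and $E^2M=0$ by Lemma \ref{lem.recur}. As $P_M\ne0$, we get $E^3M\ne0$.

Finally, $E^4M$ is finite dimensional, so Steps 1 and 2 show that $\GKdim E^iM\le4-i$ for all $i$. Thus (2) follows from (1).
\end{pf}

\section{Quadric surfaces}

\subsection{Notation and Hypotheses}
From now on $S$ is a Koszul regular algebra with $H_S(t)=(1-t)^{-4}$, $z\in S_2$ is normal and regular, and $A=S/(z)$. We assume neither that $S$ is noetherian nor that it is a domain. The hypotheses are left-right symmetric. They give $d=4$, $h_A(n)=(n+1)^2$ for $n\ge0$, and $\dim_kC=8$.

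If $M$ is a perfect $A$-module, then $P_M$ has degree at most two. Its {\sf multiplicity} $e(M):=\Delta^2P_M$ is a non-negative integer, additive on exact sequences. We have $e(A)=2$, and $\Delta^2h_A$ takes the values $1,2,2,\ldots$ in degrees $0,1,2,\ldots$. Since $G(U)$ grows at most quadratically, $\dim U_1=\dim U$. So $\Delta^2h_{G(U)}(n)=e(G(U))=\dim U$ for $n\ge0$. In the notation of Lemma \ref{lem.filt}, it follows that
\begin{equation}\label{eq.Z}
\Delta^2h_Z(n)=\Delta^2h_{Z^n}(n)\le e(Z^n).
\end{equation}

For an $A$-module $M$, put $M^\vee=E^1M$. This functor is left exact, and $M^\vee=0$ if and only if $\uHom_A(M,A)=0$. Dualizing resolutions shows that on perfect $A$-modules of projective dimension one it is a duality preserving $e$.

\subsection{Approximation by perfect modules}

\begin{lemma}\label{lem.approx}
Let $J$ be a left bounded, locally finite $A$-module with $\pdim J\le2$, having $b_n$ minimal generators in degree $n$. For each $n$ there is a perfect $A$-module $J^{(n)}$ with $\pdim J^{(n)}\le2$, and a map $J^{(n)}\to J$ with image $J_{<n}A$, such that
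\begin{enumerate}
\item $e(J^{(n)})+b_n\le\Delta^2h_J(n)$;
\item $H^2_\fm(J^{(n)})\to H^2_\fm(J)$ is injective;
\item $e(J^{(n)})$ is even if $C$ has no one-dimensional module;
\item if $J$ is finitely generated, then $J^{(n)}=J$ for $n\gg0$, so $J$ is perfect.
\end{enumerate}
\end{lemma}
\begin{pf}
Let $0\to Z\to P\to J\to0$ be the minimal free cover over $A$. Then $\pdim Z\le1$, so Lemma \ref{lem.filt} applies. Let $P'=P_{<n}A$, a finitely generated free summand of $P$. By minimality $Z^n\subset P'$, and we define $J^{(n)}=P'/Z^n$.

(1) We have $\Delta^2h_P(n)=e(P')+b_n$. Now subtract (\ref{eq.Z}).

(2) Since $H^2_\fm(P')=0=H^2_\fm(Z/Z^n)$, both maps $H^2_\fm(J^{(n)})\to H^3_\fm(Z^n)\to H^3_\fm(Z)$ are injective. Their composite factors through $H^2_\fm(J)$.

(3) Since $\dim_kC=8$, every simple $C$-module has dimension one or two. If all have dimension two, then $e(Z^n)$ is even by Lemma \ref{lem.filt}.

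(4) Here $e(Z^n)\le e(P)$, and $e(Z^n)>e(Z^{n-1})$ whenever $Z^n\ne Z^{n-1}$. So $Z^n=Z$ for $n\gg0$.
\end{pf}

\begin{lemma}\label{lem.concave}
Let $F$ be a perfect $A$-module with $\pdim F\le1$, and let $J$ be the saturation of a submodule $X\subset F$. Then $\pdim J\le2$ and
\begin{equation}\label{eq.concave}
\Delta^2h_{F/J}(n)\le e(F)-e(J^{(n)})-b_n.
\end{equation}
If $e(J^{(n)})\ge e(F)$ for $n\gg0$, then $X$ and $F/X$ are perfect and $e(F/X)=0$.
\end{lemma}
\begin{pf}
The first assertions follow from (\ref{eq.sat}), (\ref{eq.Z}) and Lemma \ref{lem.approx}(1). Under the last hypothesis, the integers $\Delta h_{F/J}(n)$ are eventually non-increasing. Since $h_{F/J}\ge0$, they cannot then become negative, so they are eventually constant. By (\ref{eq.concave}), $b_n=0$ for $n\gg0$. So $J$ is perfect by Lemma \ref{lem.approx}(4), and $e(F/J)=0$. Finally, $J/X$ is finitely generated and torsion, so finite dimensional.
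\end{pf}

\subsection{Growth in negative degrees}

\begin{proposition}\label{prop.neck}
If $M$ is a locally finite torsion-free $A$-module, then $h_M(n)$ is bounded for $n\le0$.
\end{proposition}
\begin{pf}
Let $\cX$ be the class of counterexamples, and suppose it is not empty. Let $c$ be the least value of $h_M(n)$ over all $M\in\cX$ and all integers $n$. After a shift, there is an $M\in\cX$ with $h_M(0)=c<h_M(-1)$. The submodule $M_{\le-1}A$ is also in $\cX$, so by minimality it contains $M_0$. Replace $M$ by this submodule. Then $M_{\ge-1}=M_{-1}A$, and $\Delta^2h_M(1)\ge1$ because $h_M(1)\ge c$.

\underline{Step 1.} There is a surjection $M'\to M$, bijective in degrees $\le0$, with $M'_{\ge0}=M'_0A$ and $h_{M'}(n)\ge n^2/2-O(n)$ for $n\gg0$.

\underline{Proof:}
Write $M_{\ge-1}=F/J$ with $F=M_{-1}\otimes A(1)$. Then $J$ is saturated, and (\ref{eq.concave}) with $n=1$ gives $e(F)-e(J^{(1)})\ge1$. The cokernel $N=F/J_{\le0}A$ of $J^{(1)}\to F$ therefore has the stated growth. It agrees with $M$ in degrees $-1$ and $0$. Since the relations of $A$ are quadratic, the actions on $M_{\le0}$ and on $N$ combine to make $M'=M_{<-1}\oplus N$ an $A$-module. $\lozenge$

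\underline{Step 2.} If $K\subset M'$ is not left bounded, then $K_n=M'_n$ for $n\gg0$.

\underline{Proof:}
We have $K_0\ne0$ because $M$ is torsion-free. Let $K'$ be the saturation of $K$. Then $M'/K'$ is torsion-free and has dimension less than $c$ in degree zero, so it is not in $\cX$. Hence $h_{K'}$ is unbounded in negative degrees, and the image of $K'$ in $M$ belongs to $\cX$. By minimality $K'_0=M'_0$. So $M'_{\ge0}/K_{\ge0}$ is finitely generated and torsion. $\lozenge$

Lemma \ref{lem.growth} now applies to $M'$ and gives $h_M(-n)h_{M'}(n)\le\kappa(2n+1)^2$ for $n\gg0$. By Step 1, $h_M(-n)$ is bounded, a contradiction.
\end{pf}

\subsection{Modules of multiplicity zero}

\begin{proposition}\label{prop.small}
A finitely presented $A$-module $N$ with $N^\vee=0$ is perfect, and $e(N)=0$.
\end{proposition}
\begin{pf}
Write $N=F/X$ with $F$ free of finite rank and $X$ finitely generated. Let $J$ be the saturation of $X$, and put $M=F/J$. Take $n$ so large that $X\subset J_{<n}A$, and write $Y=J^{(n)}$.

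The cokernel of $Y\to F$ is a quotient of $N$, so $F^\vee\to Y^\vee$ is injective. By (\ref{eq.dual}), $h^3_Y\ge h^3_F$.

By Lemma \ref{lem.approx}(2), $H^2_\fm(Y)$ embeds in $H^2_\fm(J)\cong H^1_\fm(M)=\omega\pi M/M$. Its preimage in $\omega\pi M$ is locally finite and torsion-free, so $h^2_Y$ is bounded by Proposition \ref{prop.neck}. For $i\ll0$, (\ref{eq.euler}) now gives
$$P_Y(i)=h^3_Y(i)-h^2_Y(i)\ge P_F(i)-O(1).$$
Hence $e(J^{(n)})\ge e(F)$ for $n\gg0$, and Lemma \ref{lem.concave} applies.
\end{pf}

\begin{proposition}\label{prop.pure}
If $Y$ is a perfect $A$-module with $\pdim Y\le2$ and $e(Y)=0$, then $Y^\vee=0$.
\end{proposition}
\begin{pf}
Take $0\to Z\to P\to Y\to0$ with $P$ free of finite rank over $A$. Then $Z$ is perfect, $\pdim Z\le1$, and $e(Z)=e(P)$. There is an exact sequence of left $A$-modules
$$0\to Y^\vee\to P^\vee\to Z^\vee\to N\to0.$$
The module $N$ is finitely presented, and $N^\vee\cong\ker(Z\to P)=0$. By Proposition \ref{prop.small} for left modules, $N$ is perfect and $e(N)=0$. So $Y^\vee$ is perfect and $e(Y^\vee)=0$.

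Since $Z^\vee$ is torsion-free, $Y^\vee$ is saturated in $P^\vee$, so $\pdim Y^\vee\le2$. The local cohomology of $P^\vee$ and $Z^\vee$ is concentrated in cohomological degree three. So $H^2_\fm(Y^\vee)\cong H^0_\fm(N)$, which is finite dimensional. By Corollary \ref{cor.parity}, $Y^\vee=0$.
\end{pf}

\subsection{The noetherian property}

\begin{theorem}\label{thm.noeth}
Let $S$ be a Koszul regular algebra with Hilbert series $(1-t)^{-4}$, let $z\in S_2$ be normal and regular, and let $A=S/(z)$. Then $A$ and $S$ are left and right noetherian, $S$ is a domain, and both algebras have the Auslander and Cohen-Macaulay properties.
\end{theorem}
\begin{pf}
If $C$ has no one-dimensional module, let $F=A$. Otherwise let $F=G(U)$ for any one-dimensional $U$. In both cases $F$ embeds in a free $A$-module, by Lemma \ref{lem.G}(2).

\underline{Claim:} If $0\ne X\subset F$, then $X$ and $F/X$ are perfect and $e(F/X)=0$.

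\underline{Proof:}
Let $J$ be the saturation of $X$. For $n\gg0$ the map $J^{(n)}\to F$ is non-zero, so $(J^{(n)})^\vee\ne0$. By Proposition \ref{prop.pure}, $e(J^{(n)})>0$. In the first case $e(J^{(n)})$ is even by Lemma \ref{lem.approx}(3), and $e(F)=2$. In the second case $e(F)=1$. Either way $e(J^{(n)})\ge e(F)$, and Lemma \ref{lem.concave} applies. $\lozenge$

So $F$ is noetherian. In the second case, Lemma \ref{lem.G}(2) gives an exact sequence
$$0\to G(U_1)(-1)\to A\to G(U)\to0$$
with $\dim U_1=1$, and both ends are noetherian. Thus $A$ satisfies the ascending chain condition on graded right ideals, so is right noetherian. By symmetry it is left noetherian.

By \cite[Lemma 8.2]{ATV1}, a graded algebra is noetherian if its quotient by a normal element of positive degree is. So $S$ is noetherian, and it is a domain by \cite[Thm. 3.9]{ATV2}. Theorem \ref{thm.ausl} applies to $S$. Both properties pass to $A$, with $4$ replaced by $3$, by Rees' lemma.
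\end{pf}

\subsection{Irreducible quadrics}

\begin{theorem}\label{thm.domain}
Under the hypotheses of Theorem \ref{thm.noeth}, the following are equivalent:
\begin{enumerate}
\item $A$ is a domain;
\item $z$ is not a product of two elements of $S_1$;
\item $C(A)$ has no one-dimensional module.
\end{enumerate}
If they hold, $Q$ is smooth if and only if $C(A)\cong M_2(k)\times M_2(k)$. If they fail, $Q$ is smooth if and only if $C(A)$ is isomorphic to $M_2(k)\times k^4$ or $k^8$.
\end{theorem}
\begin{pf}
(1) $\Rightarrow$ (2) is clear.

(2) $\Rightarrow$ (3) If $\dim U=1$, then $\partial_0\partial_1=w\otimes z$ expresses $z$ as a product of two linear forms.

(3) $\Rightarrow$ (1) Suppose $xy=0$ with $x,y\in A$ non-zero and homogeneous. By the Claim in the previous proof, $e(A/xA)=e(A/yA)=0$. But $xA$ is a quotient of a shift of $A/yA$, so $e(xA)=0$. This gives $e(A)=0$, which is false.

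The last assertions follow from Theorem \ref{thm.smooth} and the equality $\dim_kC=8$.
\end{pf}

{\bf Remark.}
All three semisimple algebras occur when ${\rm char}\,k\ne2$. Take $z=x_1^2+x_2^2+x_3^2+x_4^2$. Commuting variables give $M_2(k)\times M_2(k)$, and anticommuting variables give $k^8$. For the third, let $x_1,x_2,x_3$ anticommute, and impose $x_4x_1=x_2x_4$, $x_4x_2=x_1x_4$ and $x_4x_3=x_3x_4$. Then $C(A)$ is generated by $p=\xi_1\xi_3^{-1}$, $q=\xi_2\xi_3^{-1}$ and $v=\sqrt{-1}\,\xi_4\xi_3^{-1}$. These satisfy $p^2=q^2=v^2=1$, $pq=qp$ and $vp=qv$. So $C(A)$ is the group algebra of the dihedral group of order eight, which is $M_2(k)\times k^4$.

\subsection{}\label{sect.open}
One would like Theorem \ref{thm.noeth} in every dimension. If $R$ is Koszul and regular with Hilbert series $(1-t)^{-n}$, then $R[x]/(x^2)$ is a quadric, and it is noetherian if and only if $R$ is. For $n=3$, Theorem \ref{thm.noeth} therefore recovers the noetherian property of quantum planes \cite{ATV1}. For $n=4$, the corresponding statement would show that every Koszul regular algebra with Hilbert series $(1-t)^{-4}$ is noetherian. We have neither proved nor disproved this. The obstacle is Lemma \ref{lem.approx}: it needs the first syzygy of a saturated right ideal to be maximal Cohen-Macaulay, and that fails beyond surfaces.

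\end{document}
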